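\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\title{Quantizing the holonomy map of complex projective structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TS}{\mathcal{T}(S)}
\newcommand{\CPS}{\mathcal{CP}(S)}
\newcommand{\QFS}{\mathcal{QF}(S)}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sep}{\begin{center}\rule{120pt}{.5pt}\end{center}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{double}}
\newtheorem*{thmC}{Theorem \ref{qbers}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

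\begin{document}
\maketitle

The holonomy map of complex projective structures on a closed surface identifies a cotangent symplectic structure with Goldman's. We prove an exact quantum version of this fact. The Kauffman bracket skein algebra acts on holomorphic functions on Teichm\"uller space by differential operators of infinite order, compatibly with the mapping class group, and the symbols of these operators tend to the traces of the holonomy. Two skein algebras with dual parameters act at the same time, and Bers' simultaneous uniformization is quantized to all orders.

\tableofcontents

\section{Introduction}

The deformation space $\CPS$ of complex projective structures on a closed oriented surface $S$ of genus $g\geqslant2$ has an analytic description and a topological one. The Schwarzian derivative makes it a twisted cotangent bundle of Teichm\"uller space $\TS$, while holonomy maps it locally biholomorphically to the character variety. By a theorem of Kawai \cite{Kaw}, reproved and extended by Loustau \cite{Lou}, the two resulting symplectic forms are proportional.

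Each description has a standard quantization. The first gives differential operators on $\TS$, which is the setting of Virasoro conformal blocks. The second gives the Kauffman bracket skein algebra \cite{Tur,BFK}. H.~Verlinde \cite{HV} proposed that the two quantum theories coincide, and this was developed by Teschner and Vartanov \cite{TV} among others. Kawai's theorem is the first-order term of such an identification. Here we construct the homomorphism between the two algebras, for actual complex values of Planck's constant.

\sep

Fix $\hbar\in\C$ with $2\hbar\notin\Z$, and set
\begin{equation}\label{param}
A=e^{-\pi i\hbar/2},\qquad c=13+6(\hbar+\hbar^{-1}).
\end{equation}
Let $\Sk_A(S)$ be the skein algebra. Let $\cD^\infty(\TS)$ be the algebra of holomorphic differential operators of infinite order on $\TS$. These operators are local: they act on every germ of holomorphic function. A multicurve $\gamma$ defines both an element of $\Sk_A(S)$ and a trace function $t_\gamma$ on $\CPS$. For a simple closed curve, $t_\gamma=2\cosh(l^\C_\gamma/2)$ on quasi-Fuchsian space, where $l^\C_\gamma$ is the complex length.

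Just as an identification of $\CPS$ with $T^*\TS$ needs a zero section, our homomorphism depends on a holomorphic Lagrangian section $\sigma:\TS\to\CPS$, for instance a Bers section.

\begin{thmA}
There are algebra homomorphisms
\[L^\sigma:\Sk_A(S)\longrightarrow\cD^\infty(\TS)\]
with the following properties.
\begin{itemize}
\item[(i)] They are natural under the mapping class group, and
$L^{\sigma+d\Phi}=e^{c\Phi/12\pi}\,L^\sigma\,e^{-c\Phi/12\pi}$ for every holomorphic function $\Phi$ on $\TS$.
\item[(ii)] For all holomorphic germs $\Phi,f$ and every multicurve $\gamma$, the function
$e^{\Phi/2\pi\hbar}L^\sigma_\gamma(e^{-\Phi/2\pi\hbar}f)$ extends holomorphically to $\hbar=0$, where its value is $t_\gamma(\sigma+d\Phi)\,f$.
\item[(iii)] They are injective for all but countably many $\hbar$.
\end{itemize}
\end{thmA}

By (i), the $L^\sigma$ form a single equivariant homomorphism to an algebra of twisted operators, and the twist depends only on $c$. By (ii), its classical limit is the holonomy map on the whole of $\CPS$.

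The number $c$ is unchanged by $\hbar\mapsto1/\hbar$, so a second skein algebra acts on the same functions. Denote its operators by $\check L^\sigma$. The two actions form a modular double in the sense of Faddeev \cite{Fad}, a statement which has no meaning for power series in $\hbar$.

\begin{thmB}
If also $2/\hbar\notin\Z$, then for all multicurves $\gamma,\gamma'$, with intersection number $\gamma\cdot\gamma'$ modulo $2$,
\[L^\sigma_\gamma\,\check L^\sigma_{\gamma'}=(-1)^{\gamma\cdot\gamma'}\,\check L^\sigma_{\gamma'}\,L^\sigma_\gamma .\]
\end{thmB}

Simultaneous uniformization is a Lagrangian section over $\QFS\cong\TS\times\mathcal T(\overline S)$, so it has a generating function $\Phi(X,Y)$. It expresses that two projective structures have the same holonomy. Let $L^+$ and $L^-$ be the operators of Theorem \ref{main} in the variables $X$ and $Y$.

\begin{thmC}
There is a formal series $\mathcal Z=e^{-\Phi/2\pi\hbar}\sum_{k\geqslant0}\hbar^kf_k$, with $f_k$ holomorphic on $\QFS$ and $f_0$ nowhere zero, such that $L^+_\gamma\mathcal Z=L^-_\gamma\mathcal Z$ for every multicurve $\gamma$. It is unique up to a factor in $\C[[\hbar]]^\times$.
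\end{thmC}

The idea behind the construction comes from physics. One creates two ``degenerate fields'', carries one of them around a curve, and annihilates the pair. This is due to E.~Verlinde \cite{EV}. It was applied to Liouville theory in \cite{AGGTV,DGOT}, where the result is computed as a difference operator on the conformal blocks attached to a pants decomposition. The equations for degenerate fields are those of Belavin, Polyakov and Zamolodchikov \cite{BPZ}, written in higher genus with the Ward identities of Eguchi and Ooguri \cite{EO}. Dub\'edat \cite{Dub} studied such equations on moduli spaces rigorously, and analyzed their fusion by Frobenius series. The twist in (i) is the usual one of conformal field theory \cite{BS}. A Feynman diagram expansion of the Liouville partition function, which Theorem \ref{qbers} should be compared with, is given by Takhtajan and Teo \cite{TT}.

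To our knowledge, it had not been proved that Verlinde's recipe defines a representation of the skein algebra on arbitrary holomorphic functions, by local operators, with the holonomy map as classical limit. Our proof uses no conformal block expansion and no representation theory. It rests on three observations:
\begin{itemize}
\item[$\mathbf{(a)}$] In the charts of a Bers section, the BPZ equations are compatible because a Poincar\'e series is symmetric. The same symmetry gives McMullen's quasi-Fuchsian reciprocity \cite{McM}.
\item[$\mathbf{(b)}$] The equations have order two along the surface and order one in the moduli. Their solutions therefore continue along the surface with no loss of domain in $\TS$.
\item[$\mathbf{(c)}$] When two points collide, one of the two Frobenius solutions is a solution with two points fewer. This forces the Kauffman relations.
\end{itemize}

\sep

\emph{Note:} We do not construct an invariant Hilbert space, and we do not claim that the series in Theorem \ref{qbers} converges.

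\bigskip

\emph{Structure of the paper:} Section \ref{prelim} collects the results that we quote. Sections \ref{bpz} and \ref{sol} establish $\mathbf{(a)}$, $\mathbf{(b)}$ and the first half of $\mathbf{(c)}$. Section \ref{loop} attaches an operator to each framed link. The three theorems are proved in section \ref{compare}.

\section{Projective structures and their observables}\label{prelim}

\subsection{Lagrangian sections}

We identify $T_X^*\TS$ with the space $Q(X)$ of holomorphic quadratic differentials by the pairing $\int_X q\mu\,dA$, where $dA$ is Euclidean area in a chart. If $Z$ is a projective structure on $X$ and $q\in Q(X)$, then $Z+q$ is the structure whose charts have Schwarzian derivative $q$ in the charts of $Z$. Holomorphic $1$-forms on $\TS$ can thus be added to sections.

A Bers section $\sigma_0$ identifies $\CPS$ with $T^*\TS$, and the canonical form then equals $-i$ times Goldman's form \cite[Theorem 6.10]{Lou}. As $\TS$ is contractible, the holomorphic Lagrangian sections are exactly the sections $\sigma_0+d\Phi$ with $\Phi$ holomorphic. The simultaneous uniformization map
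\[\beta:\TS\times\mathcal T(\overline S)\to\CPS\times\mathcal{CP}(\overline S)\]
is also Lagrangian \cite[Theorem 4.3]{Lou}.

\subsection{The skein algebra and trace functions}

The algebra $\Sk_A(S)$ is spanned by isotopy classes of framed links in $S\times\R$. A positive crossing of two upward strands is set equal to $A$ times the two parallel strands plus $A^{-1}$ times the other smoothing. A trivial loop is set equal to $\delta=-A^2-A^{-2}$. The product $KK'$ places $K$ above $K'$. Multicurves without contractible components form a basis.

Let $Z\in\CPS$. The solutions of $\psi''=0$ in the charts of $Z$, regarded as densities of weight $-1/2$, form a rank two local system on the bundle of nonzero tangent vectors of $S$. Its monodromy around a fiber is $-1$. For a simple closed curve $\gamma$, let $t_\gamma(Z)$ be the trace of the monodromy along the velocity field of $\gamma$. For a multicurve, take the product over its components.

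Local systems of this kind form an affine variety $\mathcal X$, which a spin structure identifies with the $SL_2(\C)$ character variety. The variety $\mathcal X$ is reduced and irreducible, and $\gamma\mapsto t_\gamma$ is an isomorphism $\Sk_1(S)\to\C[\mathcal X]$ \cite{Bul,Bar,PS}. The holonomy map is a local biholomorphism from $\CPS$ to the smooth locus of $\mathcal X$. In particular the $t_\gamma$ are linearly independent functions on $\CPS$.

\subsection{Two results from analysis}

A differential operator of infinite order is given in coordinates by a series $\sum a_\alpha(m)\partial_m^\alpha$, where $(\alpha!\,|a_\alpha|)^{1/|\alpha|}\to0$ uniformly on compact sets.

\begin{theorem}[Ishimura \cite{Ish}]\label{ish}
A $\C$-linear endomorphism of the sheaf $\cO$ of a complex manifold which is continuous on each space $\cO(U)$ is a differential operator of infinite order.
\end{theorem}

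We also need the method of Frobenius for partial differential equations.

\begin{theorem}[Baouendi--Goulaouic \cite{BG}, Tahara \cite{Tah}]\label{frob}
Near the origin of $\C_x\times\C^N_y$, let
\[P=(x\partial_x-s_0)(x\partial_x-s_1)+xQ,\]
where $Q$ has order one in $x\partial_x,\partial_y$ and holomorphic coefficients.
\begin{itemize}
\item[(i)] Suppose that $s_1-s_0$ is not a positive integer. For each holomorphic germ $f(y)$ there is a unique holomorphic germ $u$ with $P(x^{s_0}u)=0$ and $u(0,y)=f(y)$. It depends holomorphically on parameters, on which $s_0$ and $s_1$ may depend.
\item[(ii)] Suppose that $s_1-s_0\notin\Z$. Every holomorphic solution on the universal cover of $\{0<|x|<r,\ |y|<r\}$ has the form $x^{s_0}u_0+x^{s_1}u_1$, with $u_0,u_1$ holomorphic near the origin.
\end{itemize}
\end{theorem}

\section{The Ward operators and the BPZ system}\label{bpz}

\subsection{Schiffer vector fields}

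Let $\mathcal C\to\TS$ be the universal curve. We write $m$ for local coordinates on $\TS$ and $x$ for a holomorphic coordinate along the fibers.

A Bers section $\sigma_0$ presents each fiber as $X=\Omega/\Gamma$, where $\Gamma$ is quasi-Fuchsian and the conformal structure on the other side is fixed. We normalize $\Gamma$ so that $0,1,\infty$ are fixed points of three given elements. The coordinate of $\Omega\subset\C$ is then projective for $\sigma_0$, and we call it the \emph{Bers coordinate}.

\begin{lemma}\label{schiffer}
For $z\in X$ there is a unique holomorphic section
\[W_z=\varphi(z)\cdot\partial_m+v(z,x)\,\partial_x\]
of $T\mathcal C$ over $X\setminus\{z\}$ whose projection to $T_X\TS$ is constant, and such that $v(z,x)-1/(z-x)$ is holomorphic near $x=z$. It is a quadratic differential in $z$, and
\begin{equation}\label{pair}
\varphi(z)\cdot\partial_m\Phi=-\pi\,d\Phi(z)
\end{equation}
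for functions $\Phi$ on $\TS$. In the Bers coordinate, $B(z,x):=\partial_x^3v(z,x)$ is symmetric in $z$ and $x$.
\end{lemma}

\begin{proof}
Consider a holomorphic section of $T\mathcal C$ over all of $X$. Its projection has zero Kodaira--Spencer class, so the section is vertical, and hence zero. This proves uniqueness. The transformation rule in $z$ then follows from that of the polar part.

For existence, put
\[v(z,x)=\sum_{\gamma\in\Gamma}\gamma'(z)^2\,k(\gamma z,x),\qquad k(z,x)=\frac1{z-x}+\frac{x-1}{z}-\frac{x}{z-1}.\]
The series converges because $k(\cdot,x)$ is integrable on $\C$. Let $\mu$ be a $\Gamma$-invariant Beltrami differential supported on the orbit of a small disk centered at $z$. Choose it radial on that disk, with integral $-\pi$.

By Ahlfors' formula \cite{Ahl}, the normalized quasiconformal deformation along $\mu$ has velocity $-\frac1\pi\int_\C\mu(\zeta)k(\zeta,x)\,dA(\zeta)$. By the mean value property, this equals $v(z,x)$ outside the disks. The deformation stays in the Bers slice. Therefore $[\mu]+v(z,x)\partial_x$ is $\Gamma$-invariant outside the disks, and so everywhere by analytic continuation. This gives $W_z$ and \eqref{pair}.

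Finally
\[B(z,x)=6\sum_{\gamma\in\Gamma}\frac{\gamma'(z)^2}{(\gamma z-x)^4},\]
and exchanging $z$ with $x$ exchanges the terms $\gamma$ and $\gamma^{-1}$.
\end{proof}

A \emph{configuration} on $X$ is a finite collection of nonzero tangent vectors at distinct points. A \emph{density} of weights $h_1,\dots,h_n$ is a locally defined holomorphic function of $X$ and of a configuration on $X$, homogeneous of degree $h_j$ in the $j$-th vector. In coordinates we write it $F(m,x_1,\dots,x_n)$, and we put $\partial_j=\partial/\partial x_j$.

The \emph{Ward operator} is the Lie derivative along $W_z$:
\begin{equation}\label{ward}
T(z)F=\varphi(z)\cdot\partial_mF+\sum_j\big(v(z,x_j)\,\partial_j+h_j\,v'(z,x_j)\big)F .
\end{equation}
Primes on $v$ denote derivatives in its second variable. The operator $T(z)$ does not depend on coordinates, and $T(z)F$ is a density with one more point $z$, of weight $2$. Every operator below acts with the weights of the density to which it is applied.

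\begin{lemma}\label{commute}
$T(z)T(w)F=T(w)T(z)F$.
\end{lemma}

\begin{proof}
By \eqref{ward}, the difference is the Lie derivative of $F$ along a meromorphic section of $T\mathcal C|_X$ with constant projection. The vertical component of this section is $u(z,w,x)-u(w,z,x)$, where
\[u(z,w,x)=\big(\varphi(z)\cdot\partial_m+v(z,w)\partial_w+2v'(z,w)+v(z,x)\partial_x\big)\,v(w,x).\]
At $x=w$, the polar part of $u(z,w,x)-u(w,z,x)$ is that of
\[-\frac{v(z,w)-v(z,x)}{(w-x)^2}+\frac{2v'(z,w)}{w-x}-\frac{v'(z,x)}{w-x},\]
which is zero. The same holds at $x=z$. The section is therefore holomorphic on $X$, so it vanishes.
\end{proof}

\subsection{The BPZ operators}

Give each point $x_j$ a \emph{type} $\hbar_j\in\{\hbar,1/\hbar\}$ and the weight $h_j=-\frac12-\frac34\hbar_j$. The second type is needed only for Theorem \ref{double}. These weights satisfy
\begin{equation}\label{null}
2h_j+1+\tfrac32\hbar_j=0,\qquad h_j\big(1+\tfrac23\hbar_j\big)=-\frac{\hbar_jc}{12}.
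\end{equation}
Define a first-order operator $R_j$ by the Laurent expansion
\[T(z)F=\frac{h_jF}{(z-x_j)^2}+\frac{\partial_jF}{z-x_j}+R_jF+O(z-x_j).\]
Given a holomorphic section $\sigma$, the \emph{BPZ operator} is
\[N_j^\sigma=\partial_j^2+\hbar_jR_j,\]
computed in a coordinate which is projective for $\sigma$.

\begin{lemma}\label{cov}
$N_j^\sigma F$ is a well-defined density, of weight $h_j+2$ at $x_j$. Moreover
\begin{equation}\label{change}
N_j^{\sigma+q}=N_j^\sigma+\frac{\hbar_jc}{12}\,q(x_j),\qquad
N_j^{\sigma+d\Phi}=e^{c\Phi/12\pi}N_j^\sigma e^{-c\Phi/12\pi}.
\end{equation}
\end{lemma}

\begin{proof}
Since $T(z)F$ is intrinsic, we may work in one fiber. Covariance under affine changes of coordinate is clear. So let $x=f(y)=y+ay^2/2+by^3/6+\cdots$, with $x_j=0$. Drop the index $j$, and put a tilde on quantities computed in $y$.

Expanding $f'^hF(f)$, $f'^2/f^2$ and $f'^2/f$ at $0$ gives
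\begin{align*}
\tilde F''&=F''+(2h+1)aF'+\big(hb+h(h-1)a^2\big)F,\\
\tilde R\tilde F&=RF+\tfrac32aF'+h\big(\tfrac23b-\tfrac14a^2\big)F.
\end{align*}
By \eqref{null},
\[\tilde F''+\hbar\tilde R\tilde F=F''+\hbar RF-\frac{\hbar c}{12}\big(b-\tfrac32a^2\big)F,\]
and $b-\frac32a^2$ is the Schwarzian derivative of $f$. This proves the first assertion and the first formula. The second formula follows by \eqref{pair}.
\end{proof}

\subsection{Compatibility}

\begin{propo}\label{compat}
If $\sigma$ is Lagrangian, then $N_i^\sigma N_j^\sigma F=N_j^\sigma N_i^\sigma F$ for $i\ne j$.
\end{propo}

\begin{proof}
By \eqref{change} we may assume that $\sigma=\sigma_0$, and use the Bers coordinate.

Let $E$ be an operator which acts on $z$ and $x_j$ by the Lie derivative along a holomorphic vector field $u$, plus terms that do not involve these two variables. Let $\mathrm{CT}$ denote the constant term of an expansion in $d=z-x_j$. On a power $d^k$, the Lie derivative with weight $2$ at $z$ produces the factor
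\[k\,\frac{u(z)-u(x_j)}{d}+2u'(z).\]
Expanding this factor for $k=0,-1,-2$, and evaluating derivatives of $u$ at $x_j$, we find
\[\mathrm{CT}\big(E\,T(z)F\big)=E(R_jF)+\tfrac32u''\partial_jF+\tfrac23h_ju'''F.\]
Direct differentiation gives
\[\partial_j^2(EF)=E(\partial_j^2F)+(2h_j+1)u''\partial_jF+h_ju'''F.\]
In both right-hand sides, $E$ acts with weight $h_j+2$ at $x_j$. By \eqref{null},
\begin{equation}\label{key}
\partial_j^2(EF)+\hbar_j\,\mathrm{CT}\big(E\,T(z)F\big)=E(N_jF)-\frac{\hbar_jc}{12}\,u'''(x_j)F.
\end{equation}

Take first $E=T(w)$, so that $u=v(w,\cdot)$. By Lemma \ref{commute}, equation \eqref{key} reads
\begin{equation}\label{NT}
N_jT(w)F=T(w)N_jF-\frac{\hbar_jc}{12}B(w,x_j)F.
\end{equation}
Now take $E=N_i$, so that $u=\hbar_iv(x_i,\cdot)$. Rewrite $N_iT(z)F$ by \eqref{NT}. Equation \eqref{key} becomes
\[N_jN_iF-\frac{\hbar_i\hbar_jc}{12}B(x_j,x_i)F=N_iN_jF-\frac{\hbar_i\hbar_jc}{12}B(x_i,x_j)F.\]
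The symmetry of $B$ finishes the proof.
\end{proof}

From now on $\sigma$ is Lagrangian and is left out of the notation. In proofs we take $\sigma=\sigma_0$, which \eqref{change} allows.

\section{Solutions of the BPZ system}\label{sol}

For a configuration $\bx$ of $n$ points on $X$, let $\mathcal E(\bx)$ be the space of germs at $(X,\bx)$ of densities $F$ such that $N_1F=\dots=N_nF=0$. The system is symmetric in points of the same type, so $\bx$ may be regarded as unordered. For the empty configuration, $\mathcal E(\emptyset)$ is the stalk $\cO_X$ of the structure sheaf of $\TS$.

\subsection{Continuation along the surface}

For $J\subset\{1,\dots,n\}$, put $\partial_J=\prod_{j\in J}\partial_j$.

\begin{propo}\label{cauchy}
The Cauchy data $(\partial_JF)_J$ at $\bx$ define an isomorphism $\mathcal E(\bx)\to\cO_X^{2^n}$. Every solution continues analytically along every path of configurations on $X$.

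More precisely, suppose that a path, written in the Bers coordinate, is a path of configurations for all $m$ in a polydisk $U$. Then continuation is a continuous automorphism of $\cO(U)^{2^n}$. It depends holomorphically on any holomorphic parameters in the equations.
\end{propo}

\begin{proof}
Let $\cD$ be the ring of germs of differential operators in $(m,x_1,\dots,x_n)$, and let $I$ be the left ideal generated by the $N_j$. The principal symbols $\xi_j^2$ of the $N_j$ form a regular sequence. The relations among them are therefore generated by the Koszul relations, and these lift to $\cD$ by Proposition \ref{compat}. Hence the graded ideal of $I$ is $(\xi_1^2,\dots,\xi_n^2)$, and the monomials $\partial_m^\alpha\partial_J$ form a basis of $\cD/I$ over the holomorphic functions.

In particular there are unique differential operators $M_{i,JK}$ in $\partial_m$ such that
\[\partial_i\partial_J\equiv\sum_KM_{i,JK}\,\partial_K\pmod I.\]
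Uniqueness, applied to $\partial_i\partial_j\partial_J$, shows that the matrix operators $\partial_i-M_i$ commute. Thus the BPZ system is equivalent to the flat system $\partial_iY=M_iY$ for $Y=(\partial_JF)_J$.

Give $\partial_j$ weight $1$ and $\partial_m$ weight $2$. The operators $M_{i,JK}$ are found by repeatedly replacing $\partial_j^2$ with $-\hbar_jR_j$. This lowers the order and does not raise the weight. So $M_{i,JK}$ has order at most $(|J|+1-|K|)/2$. Along a path, the entries of a product of $k$ matrices $M_i$ then have order at most $p=(k+n)/2$.

Solve the flat system along the path by iterated integrals. Take data bounded by $1$ on a relatively compact polydisk of $U$, and shrink its radius by a small $\epsilon$. Cauchy's inequality, with a loss of $\epsilon/p$ for each derivative, bounds the $k$-th term by
\[\frac{C^k}{k!}\Big(\frac p\epsilon\Big)^{p}.\]
Since $p\sim k/2$, the series converges for every $\epsilon>0$, locally uniformly in the parameters. By flatness, the sum is invariant under homotopies of the path and solves the system as a function of the endpoint. The reversed path gives the inverse map. Finally, the system determines the Taylor series of a solution from its Cauchy data.
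\end{proof}

\subsection{Collision of two points}

Let $x_1,x_2$ be two points of type $\hbar$ and weight $h$, lying in a small disk which contains no other point. Put $x=x_1-x_2$ and $y=x_2$. We call the pair \emph{tight} if both tangent vectors point in the direction $ix$. Rescaling the vectors by positive factors is a contractible choice, so we may take them equal to $ix$ in the chart.

Let $b$ be the automorphism of $\mathcal E(\bx)$ given by exchanging the two points through a counterclockwise half-turn, with the vectors kept parallel. Let $\bx'$ be $\bx$ with the pair removed.

\begin{propo}\label{fusion}
There is a decomposition $\mathcal E(\bx)=\mathcal E^0\oplus\mathcal E^1$, where $b$ acts by $-A^{-3}$ on $\mathcal E^0$ and by $A$ on $\mathcal E^1$. For $F\in\mathcal E^0$, the value of $F$ has a limit $r(F)$ as the pair collapses while staying tight. The limit does not depend on the point of collapse, and
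\[r:\mathcal E^0\longrightarrow\mathcal E(\bx')\]
is an isomorphism.
\end{propo}

\begin{proof}
Put $s_0=-2h=1+\frac32\hbar$ and $s_1=-\frac12\hbar$. These are the roots of
\[P(s)=s(s-1)+\hbar(h-s).\]
Since $\partial_1=\partial_x$ and $\partial_2=\partial_y-\partial_x$, formula \eqref{ward} gives
\begin{align}
x^2N_1&=P(x\partial_x)+\hbar x\,\partial_y+x^2Q_1,\label{n1}\\
x^2N_2&=P(x\partial_x)-2x\,\partial_y(x\partial_x)+x^2Q_2.\label{n2}
\end{align}
Here $Q_1$ and $Q_2$ are operators in $x\partial_x$ and the other derivatives, with holomorphic coefficients, and $Q_1$ has order one.

By Proposition \ref{cauchy}, a solution $F$ is holomorphic on the universal cover of a polydisk with $\{x=0\}$ removed. As $s_0-s_1=1+2\hbar\notin\Z$, Theorem \ref{frob} gives $F=x^{s_0}u_0+x^{s_1}u_1$. Each term solves all the equations separately, which defines $\mathcal E^0$ and $\mathcal E^1$. A solution in $\mathcal E^k$ is determined by its leading coefficient, and $b$ multiplies that coefficient by $e^{\pi is_k}$. This gives the stated eigenvalues.

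Now let $F=x^{s_0}(f+f_1x+\cdots)$ be the solution of $N_1F=0$ with an arbitrary leading coefficient $f$. We determine when $F$ solves the other equations.

From \eqref{n1} we get $(2+2\hbar)f_1=-\hbar\,\partial_yf$. Then \eqref{n2} gives
\[N_2F=x^{s_0-1}\big(-2(1+2\hbar)\,\partial_yf+O(x)\big).\]
So $\partial_yf=0$ is necessary for $N_2F=0$. It is also sufficient. Indeed $G=N_2F$ satisfies $N_1G=0$ by Proposition \ref{compat}, with weight $h+2$ at $x_2$. The indicial polynomial of this equation is $P(s)+2\hbar$, whose value at $s_0+k$ is $(k+1)(k+2\hbar)$. This is nonzero for integers $k\geqslant0$. Hence $G$ vanishes as soon as its term in $x^{s_0-1}$ does.

Assume that $\partial_yf=0$, and let $j\geqslant3$. With $u=v(x_j,\cdot)$, the part of $R_j$ which involves the pair is
\[\big(u(x_1)-u(x_2)\big)\partial_x+u(x_2)\partial_y+h\big(u'(x_1)+u'(x_2)\big).\]
Its contribution to the leading coefficient is $(s_0+2h)u'(y)f=0$. Therefore
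\[N_jF=x^{s_0}\big(N_j'f+O(x)\big),\]
where $N_j'$ is the BPZ operator of $\bx'$. By Proposition \ref{compat}, $N_jF$ solves an equation with the same indicial polynomial $P$. It thus vanishes exactly when $N_j'f$ does.

We have shown that $F\mapsto f$ is an isomorphism $\mathcal E^0\to\mathcal E(\bx')$. Evaluating $F$ on the two vectors $ix$ multiplies it by $(ix)^{2h}=(ix)^{-s_0}$. So $r(F)$ exists and is a nonzero constant multiple of $f$.
\end{proof}

The definition of $r$ does not depend on the coordinate, and has the following consequences.

\begin{lemma}\label{natural}
The decomposition of $\mathcal E(\bx)$ and the map $r$ commute with continuation along any path in which the pair stays tight. The maps $r$ of two disjoint tight pairs commute. On spaces of Cauchy data over a small open set of $\TS$, the maps $r$ and $r^{-1}$ are continuous.
\end{lemma}

\begin{proof}
The first assertion holds because the expansion at $x=0$ continues analytically along the diagonal.

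For two pairs, let $x,x'$ be their differences, and let $F$ belong to $\mathcal E^0$ for both. Remove from $F$ the leading powers of $x$ and $x'$. The result is holomorphic outside $\{x=x'=0\}$, hence everywhere by Hartogs' theorem. The two iterated limits therefore agree.

The leading coefficient $f$ is given by a Cauchy integral over a circle $|x|=\mathrm{const}$, so $r$ is continuous by Proposition \ref{cauchy}. It is bijective on stalks, hence on sections over any open set. Its inverse is continuous by the open mapping theorem for Fr\'echet spaces.
\end{proof}

The same statements hold for pairs of type $1/\hbar$ when $2/\hbar\notin\Z$, with $A$ replaced by $e^{-\pi i/2\hbar}$.

\section{Loop operators}\label{loop}

\subsection{Cups and caps}

For a tight pair, define the \emph{cup} $\iota:\mathcal E(\bx')\to\mathcal E(\bx)$ to be $r^{-1}$. Define the \emph{cap} $\varepsilon:\mathcal E(\bx)\to\mathcal E(\bx')$ to be $\delta r$ on $\mathcal E^0$ and zero on $\mathcal E^1$. Proposition \ref{fusion} says that
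\begin{equation}\label{kauffman}
\varepsilon\iota=\delta,\qquad b^{\pm1}=A^{\pm1}+A^{\mp1}\iota\varepsilon .
\end{equation}
By homogeneity, a full counterclockwise turn of one tangent vector acts by
\begin{equation}\label{twist}
e^{2\pi ih}=-A^3 .
\end{equation}

Consider three points of the same type in a row, with parallel vectors perpendicular to the row. Use the index $1$ for the first two points and the index $2$ for the last two. Configurations that differ by sliding points along the row are identified by continuation.

\begin{lemma}\label{zigzag}
$\varepsilon_1\iota_2=\varepsilon_2\iota_1=1$.
\end{lemma}

\begin{proof}
Put $\theta=\varepsilon_1\iota_2$ and $\theta'=\varepsilon_2\iota_1$. By Lemma \ref{natural}, a point may be moved past a tight pair on either side. That is,
\[b_2b_1\iota_2=\iota_1=b_2^{-1}b_1^{-1}\iota_2 .\]
Expanding both equalities by \eqref{kauffman}, we obtain
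\[\iota_1(1-\theta)=A^{-2}\iota_2(\theta'\theta-1)=A^{2}\iota_2(\theta'\theta-1).\]
Since $A^4\neq1$ and the cups are injective, $\theta'\theta=1$ and $\theta=1$.
\end{proof}

\subsection{The operator of a framed link}

Let $K$ be a framed link in $S\times\R$, and give a type to each component. Identify $S$ with $X\in\TS$ by the marking. Move $K$ so that the height is a Morse function on it, with distinct critical values. Away from the critical points, the framing is a nonzero vector tangent to the horizontal slice. At each critical point, turn the framing so that it is one of the two horizontal normals of $K$.

The slices of $K$ now form paths of configurations, with a tight pair born at each minimum and dying at each maximum. Reading from bottom to top, compose the continuation maps, cups and caps. The result is a linear map $L_K:\cO_X\to\cO_X$.

\begin{propo}\label{isotopy}
The map $L_K$ depends only on the isotopy class of the framed link. As $X$ varies, it is a differential operator of infinite order on $\TS$.
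\end{propo}

\begin{proof}
We first check the choice made at a critical point. Two choices differ by half-turns of the framing about $K$. Such a half-turn replaces the vectors of the tight pair by their opposites, and inserts half-turns of opposite senses on the two branches.

Let $\iota,\iota'$ be the cups for the two opposite framings, and let $\tau_1,\tau_2$ be the counterclockwise half-turns of the two vectors. A rigid rotation of the pair by $\pi$ keeps it tight. By Lemma \ref{natural} and \eqref{twist},
\[\iota'=\tau_1\tau_2\,b\,\iota=-A^{-3}\tau_1\tau_2\,\iota=\tau_1\tau_2^{-1}\iota=\tau_1^{-1}\tau_2\,\iota .\]
This is the required invariance for cups. It holds for caps as well, since they are inverse to the cups on $\mathcal E^0$ up to the factor $\delta$.

Now take a generic isotopy of $K$. As long as the height remains Morse with distinct critical values, the presentation changes only by homotopies of paths and by motions of tight pairs. These leave $L_K$ unchanged, by Proposition \ref{cauchy} and Lemma \ref{natural}. There are two kinds of exceptional times.
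\begin{itemize}
\item[$\bullet$] Two critical points exchange heights. The corresponding cups or caps commute by Lemma \ref{natural}.
\item[$\bullet$] A minimum and a maximum are created or cancelled. By the first part of the proof, we may take the framing perpendicular to the vertical plane of the zigzag. Lemma \ref{zigzag} then applies.
\end{itemize}

Finally, a presentation of $K$ on $X$ serves for all nearby surfaces. Thus $L_K$ is an endomorphism of the sheaf $\cO$. It is continuous by Proposition \ref{cauchy} and Lemma \ref{natural}, so Theorem \ref{ish} applies.
\end{proof}

\section{Comparing the two quantizations}\label{compare}

\subsection{The quantum holonomy map}

\begin{theorem}\label{main}
Give all components the type $\hbar$. Then $K\mapsto L_K$ is an algebra homomorphism $L^\sigma:\Sk_A(S)\to\cD^\infty(\TS)$, and:
\begin{itemize}
\item[(i)] $\phi_*L_K^\sigma=L^{\phi_*\sigma}_{\phi(K)}$ for every mapping class $\phi$, and
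$L^{\sigma+d\Phi}=e^{c\Phi/12\pi}L^\sigma e^{-c\Phi/12\pi}$.
\item[(ii)] For holomorphic germs $\Phi,f$ and a multicurve $\gamma$, the function
\[L_\gamma^{[\Phi]}f:=e^{\Phi/2\pi\hbar}\,L^\sigma_\gamma\big(e^{-\Phi/2\pi\hbar}f\big)\]
is holomorphic in $\hbar\in\Lambda:=(\C\setminus\frac12\Z)\cup\{0\}$. Its value at $\hbar=0$ is $t_\gamma(\sigma+d\Phi)f$.
\item[(iii)] $L^\sigma$ is injective for all but countably many $\hbar$.
\end{itemize}
\end{theorem}

\begin{proof}
The skein relations are \eqref{kauffman}. Stacking two links composes their operators. So Proposition \ref{isotopy} yields a homomorphism.

(i) The construction uses only the universal curve, the section and the link, which gives the first formula. By \eqref{change}, multiplication by $e^{c\Phi/12\pi}$ carries solutions for $\sigma$ to solutions for $\sigma+d\Phi$. It commutes with continuation and with $r$, which gives the second.

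(ii) By \eqref{pair}, the operator $L^{[\Phi]}_\gamma$ is obtained by the same construction from the equations
\[\big(\partial_j^2+\tfrac12d\Phi(x_j)+\hbar R_j\big)F=0 .\]
Their coefficients are polynomial in $\hbar$. We check that each step is holomorphic on $\Lambda$, jointly with any parameters in $\Phi$ and $f$.

For continuation this is Proposition \ref{cauchy}. For cups it is Theorem \ref{frob}(i), since $s_1-s_0=-1-2\hbar$ is never a positive integer on $\Lambda$. For caps, write $\varepsilon=r\circ A(b-A)$, and compute $r$ by a Cauchy integral over a fixed circle. This expression involves only continuation, so it too is holomorphic.

At $\hbar=0$ the equations decouple. Each one is the Schwarzian equation of the projective structure $Z=\sigma+d\Phi$. Let $V$ be its two-dimensional space of solutions. For two points, the image of the cup is the line $\Lambda^2V$, spanned by a tensor $w$. The map $b$ is the flip of $V\otimes V$, so $A(b-A)$ is $-2$ times the antisymmetrization.

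Let $\gamma$ be a simple closed curve. Present it as follows: create a pair along $\gamma$, carry the front point once around $\gamma$ with framing normal to $\gamma$, and annihilate the pair. The transport replaces $w$ by $(M\otimes1)w$, where $M$ is the monodromy along the velocity field. The antisymmetric part of this tensor is $\frac12(\operatorname{tr}M)\,w$. The moving point comes back behind the other one, which contributes a flip and hence a sign. The total factor is
\[(-2)(-1)\cdot\tfrac12\operatorname{tr}M=t_\gamma(Z).\]
A multicurve is the product of its components, so (ii) follows.

(iii) Let $\gamma_1,\dots,\gamma_k$ be distinct basis multicurves. Their trace functions are independent. We may therefore choose germs $\Phi_j$ at points $X_j$ such that the matrix $\big(L_{\gamma_i}^{[\Phi_j]}1\big)(X_j)$ is invertible at $\hbar=0$. Its determinant is holomorphic on the connected set $\Lambda$, so it has countably many zeros. There are countably many finite sets of multicurves.
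\end{proof}

We shall need the next term of the expansion. For a germ $u$ we have $L_\gamma^{[\Phi]}(e^u)=e^uL_\gamma^{[\Phi-2\pi\hbar u]}(1)$. Apply (ii) to the family $\Phi+su$. Since every germ is a difference of two exponentials, we get
\begin{equation}\label{first}
L_\gamma^{[\Phi]}f=t_\gamma f+\hbar\big(-2\pi\,\partial_pt_\gamma\cdot df+w_\gamma f\big)+O(\hbar^2).
\end{equation}
Here $t_\gamma$ is evaluated at $\sigma+d\Phi$, the term $\partial_pt_\gamma\cdot df$ is its derivative in the vertical direction $df$, and $w_\gamma$ is a function independent of $f$.

\begin{remark}
By \eqref{first}, the commutator of two loop operators is, to first order in $\hbar$, a multiple of the cotangent Poisson bracket of their trace functions. The commutator in the skein algebra is a multiple of Goldman's bracket to the same order \cite{Tur,BFK}. So the first-order term of Theorem \ref{main} is the proportionality of symplectic forms proved in \cite{Kaw,Lou}.
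\end{remark}

\subsection{The modular double}

Let $\check L$ be the homomorphism defined by components of type $1/\hbar$.

\begin{theorem}\label{double}
If $2\hbar$ and $2/\hbar$ are not integers, then
$L_\gamma\check L_{\gamma'}=(-1)^{\gamma\cdot\gamma'}\check L_{\gamma'}L_\gamma$
for all multicurves $\gamma,\gamma'$.
\end{theorem}

\begin{proof}
Both sides are holomorphic in $\hbar$, so we may assume that $\hbar-1/\hbar\notin\Z$.

Let $x_1$ have type $\hbar$ and $x_2$ have type $1/\hbar$. At $x=x_1-x_2=0$, the indicial polynomial of $N_1$ is
\[s(s-1)+\hbar(h_2-s)=\big(s+\tfrac12\big)\big(s-\tfrac32-\hbar\big).\]
By symmetry, the indicial roots of $N_2$ are $-\frac12$ and $\frac32+\frac1\hbar$. Theorem \ref{frob} writes any solution as $x^{-1/2}u_0+x^{3/2+\hbar}u_1$, and each term is annihilated by $N_2$. No indicial root of $N_2$ lies in $\frac32+\hbar+\Z$, so $u_1=0$.

Hence a full turn of $x_1$ around $x_2$ acts by $-1$. In other words, changing a crossing between strands of different types changes the sign of $L_K$. The links ``$\gamma$ above $\gamma'$'' and ``$\gamma$ below $\gamma'$'' differ by one such change at each intersection point.
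\end{proof}

\subsection{Quantum simultaneous uniformization}

Choose Lagrangian sections $\sigma^+$ for $S$ and $\sigma^-$ for $\overline S$. Since $\beta$ is Lagrangian, there is a holomorphic function $\Phi$ on $\QFS\cong\TS\times\mathcal T(\overline S)$ such that
\[\beta(X,Y)=\big(\sigma^+(X)+d_X\Phi,\ \sigma^-(Y)+d_Y\Phi\big).\]
Let $L^+$ act in the variable $X$ and $L^-$ in the variable $Y$. These operators commute with each other. Reversing the $\R$ factor identifies $\Sk_A(\overline S)$ with the opposite algebra of $\Sk_A(S)$, so $L^-_{ab}=L^-_bL^-_a$.

\begin{theorem}\label{qbers}
There is a series $F=\sum_{k\geqslant 0}\hbar^kf_k\in\cO(\QFS)[[\hbar]]$, with $f_0$ nowhere zero, such that $\mathcal Z=e^{-\Phi/2\pi\hbar}F$ satisfies $L_\gamma^+\mathcal Z=L_\gamma^-\mathcal Z$ for every multicurve $\gamma$. It is unique up to a factor in $\C[[\hbar]]^\times$.
\end{theorem}

\begin{proof}
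Let $\mathcal R$ be the skein algebra over $\C[[\hbar]]$, so that $\mathcal R/\hbar\mathcal R=\C[\mathcal X]$. Conjugate $L^\pm$ by $e^{\Phi/2\pi\hbar}$, and keep the same notation. By Theorem \ref{main}(ii), Taylor expansion in $\hbar$ makes these operators act on $\cO(\QFS)[[\hbar]]$.

The two components of $\beta$ have the same trace functions. Indeed these agree up to sign, and for a simple closed curve both are positive on the Fuchsian locus. So $L_a^+\equiv L_a^-$ modulo $\hbar$, and we may define
\[D_a=\hbar^{-1}(L_a^+-L_a^-),\qquad a\in\mathcal R .\]
We want to solve $D_aF=0$ for all $a$. These operators satisfy
\begin{equation}\label{der}
D_{ab}=L_a^+D_b+L_b^-D_a,\qquad [D_a,D_b]=D_{[a,b]/\hbar}.
\end{equation}

By \eqref{first}, the reduction of $D_a$ modulo $\hbar$ is a first-order operator. By \eqref{der}, it is a derivation in $a\in\C[\mathcal X]$. It therefore depends linearly on the $1$-form $da$ on $\QFS$.

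Let $\xi_a$ be its vector field. By \eqref{first}, $\xi_a$ vanishes at a point exactly when $da$ vanishes there on the vertical directions of both $\CPS$ and $\mathcal{CP}(\overline S)$. In $\QFS$ these are the directions $\{X=\mathrm{const}\}$ and $\{Y=\mathrm{const}\}$, which together span the tangent space. So $da\mapsto\xi_a$ is an isomorphism from the cotangent bundle to the tangent bundle.

It follows that $D_a\equiv\nabla_{\xi_a}$ modulo $\hbar$, for a holomorphic connection $\nabla$ on the trivial line bundle over $\QFS$. The second identity in \eqref{der} says that $\nabla$ is flat. As $\QFS$ is contractible, $\nabla$ has a nowhere vanishing flat section $f_0$, unique up to a constant.

Suppose inductively that $F$ satisfies $D_aF\equiv\hbar^kg_a$ modulo $\hbar^{k+1}$ for all $a$, with $k\geqslant1$. The first identity in \eqref{der} shows that $a\mapsto g_a$ is a derivation. Thus $g_a=\eta(\xi_a)$ for a holomorphic $1$-form $\eta$. The second identity shows that $\eta$ is $\nabla$-closed, so $\eta=\nabla f$ for some holomorphic $f$. Then $F-\hbar^kf$ solves the equations modulo $\hbar^{k+1}$. This proves existence.

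The lowest nonzero coefficient of any solution is flat, hence a constant multiple of $f_0$. Subtracting the corresponding multiple of $F$ and repeating proves uniqueness.
\end{proof}

By uniqueness and Theorem \ref{main}(i), the mapping class group preserves $\mathcal Z$ up to the twist and a constant factor.

\end{document}
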